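# The Siegel eigenvariety is proper over weight space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andreatta, Iovita and Pilloni showed that finite slope Siegel cuspforms of genus $g$ deform locally over weight space. We prove that these families never degenerate to infinite slope: their eigenvariety satisfies the valuative criterion of properness, in every genus and with no hypothesis on weights or Galois representations. The main tool is a gap principle for the slopes of crystalline periods of congruent Galois representations.

## 1. Introduction

Throughout, $v(p)=1$, $\log$ of a real number is taken to base $p$, and rigid spaces are over finite extensions of $\mathbf Q_p$. Let $\mathbb D$ be the closed unit disc, with coordinate $z$, and let $\mathbb D^*=\mathbb D\setminus\{0\}$.

Let $p$ be odd, $g\ge2$, and $N\ge3$ prime to $p$. The main theorems of [AIP] (Theorems 1.1 and 1.2) construct the cuspidal Siegel eigenvariety $\mathcal E$ of genus $g$ and tame level $N$. It is equidimensional and locally finite over the $g$-dimensional weight space $\mathcal W$. So every finite slope cuspidal eigenform deforms over some neighbourhood of its weight.

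This leaves open whether $\mathcal E$ has holes. Can a family of finite slope eigensystems over $\mathbb D^*$ acquire infinite slope at the puncture? Coleman and Mazur [CM] asked this for $g=1$. Following [BuC], an eigenvariety is called *proper* if every map from $\mathbb D^*$ to it extends to $\mathbb D$. (This does not assert that the weight map is quasi-compact.)

### Previous results

* The eigencurve is proper. This is due to Diao and Liu [DL], after special cases by Buzzard and Calegari [BuC] and Calegari [Cal]. Ye [Ye] gave another proof.
* Hattori and Newton [HN] deduced that components of the eigencurve of finite degree are finite over weight space.
* For Hilbert eigenvarieties, Hattori [Hat] treated certain integral weights when $p$ is unramified with residue degrees at most $2$. Zhu [Zhu] proved properness under a non-vanishing hypothesis on Sen polynomials along the disc, and unconditionally when there is only one prime above $p$.

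These results all concern $\mathrm{GL}_2$, and I know of no earlier properness theorem for Siegel eigenvarieties of genus $g\geq 2$. The method of [DL] and [Zhu] identifies a line of crystalline periods with a module of de Rham periods. In higher rank the disc may lie in a locus where some Sen weights are constant integers, and that identification is then unavailable.

### New results

**Theorem A.** *Let $w:\mathcal E\to\mathcal W$ be the eigenvariety of* [AIP].

1. *Let $Y$ be a normal rigid space and $Z\subset Y$ a nowhere dense closed analytic subset. Every morphism $Y\setminus Z\to\mathcal E$ extends uniquely to $Y$. In particular, $\mathcal E$ is proper.*
2. *An irreducible component of $\mathcal E$ with finite fibres over $\mathcal W$ is finite and surjective over a connected component of $\mathcal W$.*

Thus, for an eigenform on a component as in (2), the eigensystem deforms in a finite family over an entire component of weight space.

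Let $K/\mathbf Q_p$ be finite and let $V$ be a $p$-adic representation of $G_K$. A *slope* of $V$ is the valuation of an eigenvalue of $\varphi$ on
$$D^+_{\rm cris}(V)=(B^+_{\rm cris}\otimes_{\mathbf Q_p} V)^{G_K}.$$
Theorem A rests on the following local result, valid for every prime $p$.

**Theorem B (gap principle).** *Let $\Omega$ be an affinoid with a fixed closed embedding in a closed unit polydisc. Let $V$ be a locally free family of representations of $G_{\mathbf Q_p}$ of rank $d$ over $\Omega$. There is a constant $C$ with the following property.*

*Let $x_0,\dots,x_d\in\Omega(\overline{\mathbf Q}_p)$ have coordinates congruent modulo $p^m$, and let $h_j$ be a slope of $V_{x_j}$. If $h_0\ge C$ and $h_j\ge(p+1)h_{j-1}$ for $1\le j\le d$, then*
$$m\le C\log h_d .$$

The logarithm cannot be improved. The character $\mathbf Q_p(-k)$ has slope $k$ for $k\geq0$, and one can take $k=(p-1)p^m$ and $k=(p^2-1)p^m$.

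Theorem B has no hypothesis on Sen weights, so it also removes Zhu's hypothesis.

**Corollary C.** *The conclusion of Theorem A(1) holds for the cuspidal Hilbert eigenvariety of* [AIP2], *for every totally real field and every $p$. It also holds for the trianguline varieties of* [BHS], *in every rank and over every $p$-adic field.*

The Hilbert case uses one input from the preprint [Zhu], stated in §6. Theorems A and B are independent of that preprint.

### Method

A period of slope $h$ solves a linear differential equation of rank $d$ on a fixed annulus. Its Frobenius equation forces its dominant monomial to have degree comparable to $h$. Periods of congruent representations approximately solve the same equation. We show that approximate solutions with very different degrees are linearly independent, because a nonzero integer $a$ satisfies $v(a)\le\log|a|$. So there cannot be $d+1$ of them.

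This comparison of archimedean and $p$-adic size is in the spirit of the $p$-adic exponents of Christol and Mebkhout [ChM]. The reduction of properness to the non-vanishing of a bounded function follows [DL].

## 2. Approximate solutions of a differential equation

Let $J\subset(0,\infty)$ be a compact interval of positive length with rational endpoints. Let $R^J$ be the ring of analytic functions over $\mathbf C_p$ on the annulus $v(X)\in J$, and put $\theta=X\,d/dX$. For $f=\sum f_nX^n\in R^J$ and $s\in J$, put
$$v_s(f)=\min_n\,(v(f_n)+ns).$$
For vectors, matrices and exterior products, take the minimum over the standard coordinates.

For a nonzero vector $e$, the function $s\mapsto v_s(e)$ is concave and piecewise affine. If $s$ is irrational, the minimum is attained at a unique exponent $n_s(e)\in\mathbf Z$, which is the derivative of this function at $s$.

Fix an irrational $s$. The Laurent series with $v(f_n)+ns\to\infty$ form a field containing $R^J$, since a nonzero such series is a monomial times $1+\eta$ with $v_s(\eta)>0$. On this field $v_s$ and $n_s$ take products to sums, and $v_s(\theta f)\ge v_s(f)$. Looking at the coefficient of $X^{n_s(f)}$ gives
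$$v_s(\theta f+af)\le v_s(f)+v\big(n_s(f)+a\big)\qquad(f\ne0,\ a\in\mathbf Z).\tag{1}$$

**Lemma 1.** *Fix $J$, integers $n,d\geq1$, and real numbers $c\ge0$ and $0<\varepsilon\le1$. There is a constant $C_1$ with the following property.*

*Let $C_1\le H_0\le\dots\le H_d$ and $m\ge C_1\log H_d$. Let $M\in\mathrm{Mat}_n(R^J)$, and let $e_0,\dots,e_d\in(R^J)^n$ be nonzero. Suppose that for all irrational $s\in J$:*

*(i) $v_s(M)\ge-c$, and $v_s(\theta e_j-Me_j)\ge v_s(e_j)+m$ for all $j$;*

*(ii) $|n_s(e_j)|\le H_j$ for all $j$, and $|n_s(e_j)-n_s(e_i)|\ge\varepsilon H_j$ for $i<j$.*

*Then for some $s\in J$,*
$$v_s(e_0\wedge\dots\wedge e_d)\le\sum_jv_s(e_j)+C_1\log H_d .$$

*Proof.* We take $C_1\ge2^{d+1}$, sufficiently large in terms of $J,d,c,\varepsilon$.

**Step 1: choice of $s$.** Put $F_j(s)=v_s(e_j)$ and $\delta_j=H_j^{-2/3}$. Let $J'=[\alpha,\beta]$ be the middle third of $J$. We may assume $\delta_j<|J'|$. The function
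$$G_j(s)=F_j'(s-\delta_j)-F_j'(s+\delta_j)$$
is defined almost everywhere on $J'$ and is nonnegative. Moreover
$$\int_{J'}G_j=\int_{\alpha-\delta_j}^{\alpha+\delta_j}F_j'-\int_{\beta-\delta_j}^{\beta+\delta_j}F_j'\le4\delta_jH_j.$$
So the set where $G_j>1/\delta_j$ has measure at most $4\delta_j^2H_j=4H_j^{-1/3}$. For $C_1$ large we can therefore fix an irrational $s\in J'$ with $G_j(s)\le1/\delta_j$ for all $j$.

Put $a_j=n_s(e_j)$. By concavity, $|F_j'-a_j|\le 1/\delta_j$ on $[s-\delta_j,s+\delta_j]$. Hence on that interval
$$F_j(\sigma)\ge F_j(s)+a_j(\sigma-s)-1.$$
Let $c_jX^{a_j}$ be a monomial in a coordinate of $e_j$ that attains $v_s(e_j)$. Put $y_j=e_j/(c_jX^{a_j})$ and $\partial=\theta-M$. Then
$$v_s(y_j)=0,\qquad v_\sigma(y_j)\ge-1\ \text{ for }|\sigma-s|\le\delta_j,\qquad v_s\big((\partial+a_j)y_j\big)\ge m.\tag{2}$$

**Step 2: an induction.** Put $b_k=v_s(y_0\wedge\dots\wedge y_k)\in[0,\infty]$. It suffices to prove
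$$b_k\le(2^{k+1}-2)\log H_k\qquad(0\le k\le d).$$
We have $b_0=0$. Assume the bound for $k-1$, and write $b=b_{k-1}$. It is enough to show that $b_k\le2b+2\log H_k$. Suppose not. Since $m\ge2^{d+1}\log H_d$, we get
$$\mu:=\min(m,b_k)>2b+2\log H_k .$$

Choose $k$ rows on which the minor $\Delta$ of $(y_0,\dots,y_{k-1})$ has $v_s(\Delta)=b$. Cramer's rule gives
$$y_k=\sum_{j<k}f_jy_j+y',\qquad f_j=\Delta_j/\Delta,\tag{3}$$
where $y'$ vanishes in the chosen rows. Up to sign, each $\Delta_j$ is a $k\times k$ minor of $(y_0,\dots,y_k)$, and each remaining entry of $\Delta y'$ is a $(k+1)\times(k+1)$ minor. Therefore
$$v_s(f_j)\ge-b,\qquad v_s(y')\ge\mu-b>0.$$
As $v_s(y_k)=0$, some $i<k$ has $v_s(f_i)\le0$, that is, $v_s(\Delta_i)\le b$. Fix this $i$.

Put $g_j=\theta f_j+(a_k-a_j)f_j$. We derive incompatible bounds for $v_s(g_i)$.

*Lower bound.* Applying $\partial+a_k$ to (3) gives
$$\sum_{j<k}g_jy_j=(\partial+a_k)y_k-\sum_{j<k}f_j(\partial+a_j)y_j-(\partial+a_k)y'.$$
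The right side has valuation at least $\mu-b-c$. Cramer's rule on the same rows gives, for $C_1$ large,
$$v_s(g_i)\ge\mu-2b-c>2\log H_k-c\ge\log(3H_k).\tag{4}$$

*Upper bound.* Let $P$ be $\Delta$ or $\Delta_i$. Since $\delta_k\le\delta_j$ for $j\le k$, (2) gives
$$-k\le v_{s\pm\delta_k}(P)\le v_s(P)\pm n_s(P)\delta_k\le b\pm n_s(P)\delta_k.$$
So $|n_s(P)|\le(b+k)H_k^{2/3}$. For $C_1$ large it follows that
$$|n_s(f_i)|\le2(2^d\log H_k+d)H_k^{2/3}<\varepsilon H_k.$$
By (ii), the integer $n_s(f_i)+a_k-a_i$ is nonzero and has absolute value at most $3H_k$. Now (1) gives $v_s(g_i)\le\log(3H_k)$, contradicting (4). ∎

## 3. Proof of Theorem B

Write $\Omega=\operatorname{Sp}A$, and let $R_A^I$ be the ring of functions on $\Omega\times\{v(X)\in I\}$. Let $\chi$ be the cyclotomic character and $\Gamma=\mathrm{Gal}(\mathbf Q_p(\mu_{p^\infty})/\mathbf Q_p)$. As usual, $\varphi(X)=(1+X)^p-1$ and $\gamma(X)=(1+X)^{\chi(\gamma)}-1$, and $t$ is the $p$-adic logarithm of $1+X$.

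We use the following standard facts; see [KPX, §2.2], [Ber] and [Bel].

* For some rational $0<r<1/(p-1)$, the $(\varphi,\Gamma)$-module $D_{\rm rig}(V)$ comes from a projective $R_A^{(0,r]}$-module $D^{(0,r]}$ of rank $d$. Its Frobenius $\varphi_D$ induces an isomorphism $\varphi^*D^{(0,r]}\simeq D^{(0,r/p]}$. These data commute with specialization.
* The left inverse $\psi$ of $\varphi_D$ maps $D^{(0,r'/p]}$ to $D^{(0,r']}$ for $r'\le r$.
* On closed annuli the action of $\Gamma$ differentiates to an $A$-linear operator $\nabla$ with $\nabla(fe)=t(1+X)f'(X)e+f\nabla e$.
* For every point $x$, we have $D^+_{\rm cris}(V_x)=D_{\rm rig}(V_x)^\Gamma$, compatibly with Frobenius.

**Matrices.** Realize $D^{(0,r]}$ as the image of an idempotent $\Xi\in\mathrm{Mat}_n(R_A^{(0,r]})$. On column vectors, let $\varphi$ and $\theta$ act coordinatewise. The Frobenius isomorphism and its inverse are linear maps between direct summands of free modules. So there are matrices $\Phi,\Phi'$ over $R_A^{(0,r/p]}$ with
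$$\varphi_D(e)=\Phi\,\varphi(e),\qquad\varphi(e)=\Phi'\varphi_D(e)\qquad(e\in D^{(0,r]}).\tag{5}$$

Choose $J\subset[r/p^2,r/p]$ as in §2 such that $t$ has no zero on the annulus $v(X)\in J$. The map
$$e\longmapsto\theta e-\frac{X}{t(1+X)}\nabla e$$
from $D^J$ to $(R_A^J)^n$ is $R_A^J$-linear. It is therefore the restriction of a matrix $M$. Every $\Gamma$-invariant $e$ in the fibre at $x$ satisfies $\theta e=M(x)e$.

Lift the entries of these matrices from $\Omega$ to the ambient polydisc. We obtain $c\ge0$ such that, for $P\in\{\Xi,\Phi,\Phi',M\}$ and all points $x\equiv x'\bmod p^m$,
$$v_s(P(x))\ge-c,\qquad v_s(P(x)-P(x'))\ge m-c.\tag{6}$$
Here $s$ ranges over $J$ for $M$, and over $[r/p^3,r/p]$ for the other matrices.

**Degrees of periods.** After extending scalars, choose a nonzero $e_j\in D_{\rm rig}(V_{x_j})^\Gamma$ with $\varphi_De_j=\alpha_je_j$ and $v(\alpha_j)=h_j$. Iterating $e_j=\alpha_j\psi(e_j)$ shows that $e_j$ is defined on the whole annulus $0<v(X)\le r$.

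For $s<1/(p-1)$ we have $v_s(\varphi(X)/X^p-1)>0$, and hence $v_s(\varphi f)=v_{ps}(f)$. So (5) and (6) give
$$|v_{ps}(e_j)-v_s(e_j)-h_j|\le c\qquad(r/p^3\le s\le r/p).$$
Let $s\in J$ be irrational. By concavity, $n_s(e_j)$ lies between the slopes of the chords of $\sigma\mapsto v_\sigma(e_j)$ over $[s,ps]$ and over $[s/p,s]$. Thus
$$h_j-c\le(p-1)s\,n_s(e_j)\le p(h_j+c).\tag{7}$$

Take $C\ge2(p+1)^2c$ and put $H_j=2p^3h_j/r$. Then (7) gives $0\le n_s(e_j)\le H_j$. For $i<j$ it gives
$$(p-1)s\big(n_s(e_j)-n_s(e_i)\big)\ge h_j-ph_i-(p+1)c\ge\frac{h_j}{2(p+1)}.$$
Since $(p-1)s\le r$, hypothesis (ii) of Lemma 1 holds with $\varepsilon=1/(4p^3(p+1))$. By (6), hypothesis (i) holds for the matrix $M(x_0)$, with $m-c$ in place of $m$. Enlarge $C$ so that $H_0\ge C_1$.

**Conclusion.** Suppose that $m-c>C_1\log H_d$. Since $e_j=\Xi(x_j)e_j$, we have
$$v_s(e_j-\Xi(x_0)e_j)\ge v_s(e_j)+m-c.$$
The $d+1$ vectors $\Xi(x_0)e_j$ have zero exterior product, because $\Xi(x_0)$ has rank $d$. Therefore
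$$v_s(e_0\wedge\dots\wedge e_d)\ge\sum_jv_s(e_j)+m-c\qquad\text{for all }s\in J.$$
This contradicts Lemma 1. Hence $m\le c+C_1\log(2p^3h_d/r)$, and the theorem follows after enlarging $C$. ∎

## 4. An extension criterion

Let $T:G_{\mathbf Q_p}\to\mathcal O(Y)$ be a continuous pseudocharacter on a reduced rigid space. For a geometric point $y$, write $V(T_y)$ for the semisimple representation with trace $T_y$.

The functor $D^+_{\rm cris}$ is left exact. So a Frobenius eigenvalue occurring in $D^+_{\rm cris}(V)$ also occurs in $D^+_{\rm cris}(V^{\rm ss})$.

We use [BC, Lemma 7.8.11] in the following form.

**(F)** If $Y$ is an integral affinoid, there are a finite surjection $Y_1\to Y$ with $Y_1$ normal and connected, a blow-up $Y'\to Y_1$, and a locally free family $V$ on $Y'$ with trace $T$. The fibres of $V$ are semisimple on a dense Zariski open subset. If $Y$ is a curve, then $Y'=Y_1$.

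**Proposition 2.** *Let $T:G_{\mathbf Q_p}\to\mathcal O(\mathbb D^*)$ be a continuous pseudocharacter. There are no constants $0<c_1\le c_2$ such that $V(T_z)$ has a slope in $[c_1v(z),c_2v(z)]$ whenever $v(z)$ is sufficiently large.*

*Proof.* Suppose such constants exist, and let $d$ be the dimension of $T$. Each $T(\sigma)$ is bounded by $1$, since its values are traces in representations of a compact group. It therefore extends to $\mathbb D$. The extended pseudocharacter is continuous, because the supremum norm on $\mathbb D$ equals that on the circle $|z|=1$.

Apply (F) to $\mathbb D$, and choose a point of the smooth curve $Y'$ above $0$. After a finite extension of scalars, a small neighbourhood of this point is a closed unit disc $\Omega$, with coordinate $y$ centred at the point. We may assume that for $y\ne0$ the fibre $V_y$ is semisimple and $v(z(y))=e\,v(y)+b$, with $e\ge1$ and $b$ constant. Thus, for suitable $0<c_3\le c_4$, the fibre $V_y$ has a slope in $[c_3v(y),c_4v(y)]$ whenever $y\neq 0$ and $v(y)$ is large.

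Choose an integer $q\ge(p+1)c_4/c_3$, and put $y_j=p^{mq^j}$ for $0\le j\le d$. These points are congruent modulo $p^m$. For large $m$ the corresponding slopes satisfy
$$h_0\ge c_3m,\qquad h_j\ge(p+1)h_{j-1},\qquad h_d\le c_4q^dm.$$
Theorem B gives $m\le C\log(c_4q^dm)$ for all large $m$, which is false. ∎

Now let $W$ be a finite disjoint union of open unit polydiscs. Let $E$ be a reduced rigid space with a map $w:E\to W$ and units $u_1,\dots,u_l\in\mathcal O(E)^\times$. Consider the following conditions.

* **(E1)** The map $(w,u_1,\dots,u_l):E\to W\times\mathbf G_m^l$ is finite.
* **(E2)** Each $u_i$ is bounded above every affinoid of $W$.
* **(E3)** For each $i$ there are $\nu_i>0$ and a continuous pseudocharacter $T_i:G_{\mathbf Q_p}\to\mathcal O(E)$ such that every $V(T_{i,x})$ has a slope $\nu_iv(u_i(x))+O(1)$. The error term is bounded above every affinoid of $W$.

Here "bounded above an affinoid $B$" means bounded in absolute value on $w^{-1}(B)$. In (E3) one may replace $G_{\mathbf Q_p}$ by $G_K$ for any finite $K/\mathbf Q_p$. Indeed, one can induce the pseudocharacter, and induction preserves $D^+_{\rm cris}$ by Shapiro's lemma.

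**Proposition 3.** *If* (E1)–(E3) *hold, then $E$ has the extension property of Theorem A(1).*

*Proof.* Let $f:Y\setminus Z\to E$ be given. An extension is unique, since $E$ is separated and $Y$ is reduced. So we may assume that $Y$ is a connected affinoid.

By the Riemann extension theorem [Lüt, Theorem 1.6], bounded functions on $Y\setminus Z$ extend to $Y$. In particular $Y\setminus Z$ is connected, so it maps to one polydisc of $W$, and the coordinates of $w\circ f$ extend to $Y$. They have absolute value less than $1$ everywhere, since the locus where one has absolute value at least $1$ is open and contained in $Z$. By the maximum principle, $w\circ f$ extends to a map from $Y$ into an affinoid of $W$. By (E2), each $f^*u_i$ extends to some $\tilde u_i\in\mathcal O(Y)$.

Suppose that $\tilde u_i(y_0)=0$. Then $y_0\in Z$. Choose an irreducible curve through $y_0$ not contained in $Z$, and normalize it. After extending scalars, a small disc in the normalization gives a map $\mathbb D\to Y$ sending $0$ to $y_0$ and $\mathbb D^*$ into $Y\setminus Z$. Near $0$ we have $v(\tilde u_i(z))=a\,v(z)+b$ with $a\ge1$. By (E3), the pullback of $T_i$ to $\mathbb D^*$ contradicts Proposition 2.

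So every $\tilde u_i$ is a unit, and we obtain a map $Y\to W\times\mathbf G_m^l$. By (E1), the pullback $E_Y$ of $E$ is an affinoid, finite over $Y$. The map $f$ is a section of it over $Y\setminus Z$. Functions on $E_Y$ are bounded, so their pullbacks along this section extend to $Y$. The resulting $\mathcal O(Y)$-algebra map $\mathcal O(E_Y)\to\mathcal O(Y)$ extends $f$. ∎

To verify (E3) we interpolate periods, as in [Kis] and [KPX].

**Lemma 4.** *Let $Y$ be normal and connected, let $T:G_{\mathbf Q_p}\to\mathcal O(Y)$ be a continuous pseudocharacter, and let $\alpha\in\mathcal O(Y)^\times$. Put*
$$\Sigma=\{y: D^+_{\rm cris}(V(T_y))^{\varphi=\alpha(y)}\ne0\}.$$
*If $\Sigma$ is Zariski dense in some nonempty affinoid open of $Y$, then $\Sigma=Y$.*

*Proof.* Suppose first that $Y$ is affinoid and $\Sigma$ is Zariski dense in $Y$. Take $Y'$ and $V$ from (F), and let $\Sigma'\subset Y'$ be the locus where $D_{\rm rig}(V_y)^{\Gamma=1,\varphi=\alpha(y)}\ne0$. The cohomology of a family of $(\varphi,\Gamma)$-modules is a perfect complex compatible with base change [KPX, Theorems 4.4.3 and 4.4.5]. By semicontinuity, $\Sigma'$ is Zariski closed.

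Let $Z'\subsetneq Y'$ be a closed analytic subset outside which the fibres are semisimple. If $\Sigma'\ne Y'$, then the image of $\Sigma'\cup Z'$ in $Y$ is a closed analytic subset of smaller dimension containing $\Sigma$. This is impossible. So $\Sigma'=Y'$, and passing to semisimplifications gives $\Sigma=Y$.

In general, cover $Y$ admissibly by connected affinoids. Each is irreducible, so its nonempty open subsets are Zariski dense. If $\Sigma$ contains one connected affinoid, the first case shows that it contains every connected affinoid meeting that one. Since $Y$ is connected, $\Sigma=Y$. ∎

## 5. Proof of Theorem A

We may give $\mathcal E$ its reduced structure. Let $u_i\in\mathcal O(\mathcal E)^\times$ be the eigenvalue of $U_{p,i}$, and put $u=u_1\cdots u_g$. Call an algebraic weight $(k_1,\dots,k_g)$ *$R$-regular* if $k_i-k_{i+1}\ge R$ for $1\le i\le g$, where $k_{g+1}=0$.

### 5.1 Facts about $\mathcal E$

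We use the following results of [AIP].

**(S1)** ([AIP, Theorem 1.2 and §8.1].) The space $\mathcal E$ is equidimensional of dimension $g$, and is covered by affinoids finite over affinoid opens of $\mathcal W$. Via $(w,u^{-1})$ it is finite over the spectral variety, a Fredholm hypersurface in $\mathcal W\times\mathbf A^1$.

**(S2)** ([AIP, §6 and §8.1].) Over an affinoid of $\mathcal W$, the $U_{p,i}$ are bounded operators on the Banach module defining $\mathcal E$. The double coset operators away from $Np$ are sums of pullbacks along isomorphisms. They do not increase the supremum norm, so their eigenvalues are integral.

**(S3)** (Classicality: [AIP, Theorems 1.1(5) and 7.1.1], [BPS]; see also [BP] for the cuspidal version.) For every $H$ there is $R$ such that every point of $R$-regular weight with all $|v(u_i)|\le H$ comes from a classical cuspidal eigenform of Iwahori level at $p$.

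**(S4)** ([AIP, §6.2].) Let $I$ be the Iwahori subgroup. Put $t_i=\mathrm{diag}(p^21_i,p1_{2g-2i},1_i)$ for $i<g$, and $t_g=\mathrm{diag}(p1_g,1_g)$. Let $[It_iI]$ be the unnormalized sum of pullbacks along the corresponding isogenies. On classical forms of weight $(k_1,\dots,k_g)$,
$$U_{p,i}=p^{-i(g+1)-(k_{i+1}+\dots+k_g)}[It_iI]\quad(i<g),\qquad U_{p,g}=p^{-g(g+1)/2}[It_gI].$$
In this normalization the scalar $p$ acts by $p^{k_1+\dots+k_g}$ times a diamond operator, whose order divides $n_N=\#(\mathbf Z/N)^\times$.

Conditions (E1) and (E2) follow from (S1) and (S2). It remains to verify (E3).

### 5.2 Galois representations at classical points

Fix an isomorphism $\mathbf C\simeq\overline{\mathbf Q}_p$. For $\ell\nmid Np$, the trace of the Satake parameter in the standard representation of dimension $2g+1$ is given by a $\mathbf Z[1/\ell]$-combination of double cosets. By (S2) it defines a function $a_\ell\in\mathcal O(\mathcal E)$ bounded by $1$.

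Put $\nu_i=1$ for $i<g$ and $\nu_g=2$. For an algebraic weight, put $\lambda_j=k_j-j$.

**Lemma 5.** *For every $H$ there is $R$ with the following property. Let $x\in\mathcal E(\overline{\mathbf Q}_p)$ have $R$-regular weight and satisfy $|v(u_i(x))|\le H$ for all $i$. Then there is a continuous representation $\rho_x:G_{\mathbf Q}\to\mathrm{GL}_{2g+1}(\overline{\mathbf Q}_p)$ such that:*

*(a) $\rho_x$ is unramified at each $\ell\nmid Np$, and $\operatorname{tr}\rho_x(\mathrm{Frob}_\ell)=a_\ell(x)$;*

*(b) $\rho_x$ is crystalline at $p$, with filtration jumps $0,\pm\lambda_1,\dots,\pm\lambda_g$ and Frobenius eigenvalues $1,\beta_1^{\pm1},\dots,\beta_g^{\pm1}$;*

*(c) for some $\zeta$ with $\zeta^{n_N}=1$,*
$$u_i(x)^{\nu_i}=\zeta\,p^{\lambda_1+\dots+\lambda_i}\beta_1\cdots\beta_i\qquad(1\le i\le g).\tag{8}$$

*Proof.* By (S3), $x$ occurs in a cuspidal automorphic representation $\pi$ of $\mathrm{GSp}_{2g}$. On $\mathfrak{sp}_{2g}$ its infinitesimal character is $(\lambda_1,\dots,\lambda_g)$.

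*The component at $p$.* By [Cas, §2], $\pi_p$ is a subquotient of the normalized induction of an unramified character $\xi$ such that $[It_iI]$ has eigenvalue $q(t_i)^{1/2}\xi(t_i)$ on our eigenvector. Here $q(t)=\#(ItI/I)$.

Let $\tau_j$ be the diagonal element of $\mathrm{Sp}_{2g}(\mathbf Q_p)$ with $p$ in position $j$, $p^{-1}$ in position $2g+1-j$, and $1$ elsewhere. Put $\beta_j=\xi(\tau_j)$. Then
$$t_i^{\nu_i}=p\,\tau_1\cdots\tau_i,\qquad q(t_i)^{\nu_i/2}=p^{\sum_{j\le i}(g+1-j)},\qquad\xi(p)=\zeta p^{k_1+\dots+k_g}.$$
Substituting in (S4) gives (8).

In particular $|v(\beta_j)+\lambda_j|\le3H$. The values of $\xi$ on coroots are the $\beta_j^{\pm1}$ and the $\beta_i^{\pm1}\beta_j^{\pm1}$ with $i\neq j$. For large $R$, all of them have valuation outside $[-1,1]$. So $\xi$ is regular and its induction is irreducible [Cas, §3]. Thus $\pi_p$ is unramified, with standard Satake parameters $1,\beta_j^{\pm1}$.

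*Transfer.* Restrict $\pi$ to $\mathrm{Sp}_{2g}$ and choose a cuspidal constituent unramified outside $N$. By [CFK, Theorem 0.1 and §2], it has an automorphic transfer to $\mathrm{GL}_{2g+1}$, compatible at infinity and at all primes not dividing $N$. Let $\Pi_1,\dots,\Pi_n$ be the cuspidal support of the transfer. Their infinitesimal characters $\Lambda_j$ partition $\Lambda=\{0,\pm\lambda_1,\dots,\pm\lambda_g\}$. So each $\Pi_j$ is regular algebraic up to a half-integral twist.

Write $\Pi_j$ as a unitary representation twisted by $|\det|^{s_j}$, with $s_j$ real. The standard Satake parameters of an unramified unitary representation of $\mathrm{Sp}_{2g}(\mathbf Q_\ell)$ have complex absolute values in $[\ell^{-g},\ell^g]$. Looking at the central character of $\Pi_j$ gives $|s_j|\le g$.

By Clozel's purity lemma [Clo, Lemme 4.9], $\Lambda_j$ is stable under $a\mapsto2s_j-a$. For large $R$, every nonzero sum of two elements of $\Lambda$ has absolute value greater than $2g$. Hence $s_j=0$ and $\Lambda_j=-\Lambda_j$. By the Jacquet–Shalika theorem, duality permutes the $\Pi_j$. Since the $\Lambda_j$ are disjoint, each $\Pi_j$ is self-dual.

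Each $\Pi_j$ therefore has a Galois representation matching its Satake parameters outside $Np$. This representation is crystalline at $p$, with weights given by $\Lambda_j$ and Frobenius eigenvalues given by the Satake parameters at $p$. This is the work of many authors; see [BLGGT, Theorem 2.1.1]. Let $\rho_x$ be the direct sum of these representations. ∎

Call $x$ *good* if it has algebraic weight with $\lambda_1>\dots>\lambda_g>0$ and admits a representation $\rho_x$ satisfying (a)–(c).

### 5.3 Density and interpolation

Let $\mathcal C$ be an irreducible component of $\mathcal E$. By (S1), its image in the spectral variety is an irreducible component. By [Con, §§4.2–4.3], this image is the zero locus of a Fredholm series
$$Q=1+\sum_{n\ge1}c_nS^n\ne1\tag{9}$$
over a connected component $\mathcal W^\circ$ of $\mathcal W$. Here $S$ pulls back to $u^{-1}$.

**Lemma 6.** *The normalization $\widetilde{\mathcal C}$ has a nonempty connected affinoid open in which the points lying over good points are Zariski dense.*

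*Proof.* The image $w(\mathcal C)$ contains every weight at which some $c_n$ is nonzero. Algebraic weights are Zariski dense in $\mathcal W^\circ$, so $\widetilde{\mathcal C}$ has a point of algebraic weight $\kappa_0$. By (S1), this point has a connected affinoid neighbourhood $\Omega$ that is finite over a closed polydisc $B$ centred at $\kappa_0$. Both are irreducible of dimension $g$, so $\Omega\to B$ is surjective.

The $u_i$ are units on $\Omega$, so $|v(u_i)|\le H$ there for some $H$. For every $R$, the $R$-regular weights in $B$ are Zariski dense in $B$. Their preimage is therefore Zariski dense in $\Omega$. Now apply Lemma 5. ∎

In particular, good points are Zariski dense in $\mathcal E$. Since $\mathcal E$ is reduced and finite over $\mathcal W\times\mathbf A^1$, its ring of functions bounded by $1$ is compact [BC, Lemma 7.2.11]. By [Che, Proposition 7.1.1], there is a continuous pseudocharacter $T:G_{\mathbf Q}\to\mathcal O(\mathcal E)$ with $T(\mathrm{Frob}_\ell)=a_\ell$. It specializes to $\operatorname{tr}\rho_x$ at good points.

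Let $\kappa^{\rm un}$ be the universal weight on $\mathcal E$. Define
$$\eta_i=\chi^{i(i+1)/2}\,\kappa^{\rm un}(\underbrace{\chi,\dots,\chi}_{i},1,\dots,1)^{-1},\qquad T_i=\big(\eta_i\cdot{\textstyle\bigwedge^i}T\big)\big|_{G_{\mathbf Q_p}}.$$
Here $\bigwedge^iT$ is defined by Newton's identities. Each $T_i$ is a continuous pseudocharacter, since the defining identities can be checked at points.

At a good point $x$, the character $\eta_i$ specializes to $\chi^{-(\lambda_1+\dots+\lambda_i)}$. So $\bigwedge^i\rho_x\otimes\eta_{i,x}$ is crystalline with all filtration jumps nonnegative, and for such a representation $D^+_{\rm cris}=D_{\rm cris}$. By (8), one of its Frobenius eigenvalues is
$$p^{\lambda_1+\dots+\lambda_i}\beta_1\cdots\beta_i=\zeta^{-1}u_i(x)^{\nu_i}.$$

Extend scalars to contain the $n_N$-th roots of unity. On the irreducible affinoid of Lemma 6, one of the finitely many values of $\zeta$ occurs on a Zariski dense set. Apply Lemma 4 to each $\widetilde{\mathcal C}$, with $\alpha=\zeta^{-1}u_i^{\nu_i}$. We obtain:
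$$V(T_{i,x})\text{ has the slope }\nu_i\,v(u_i(x))\quad\text{for every }x\in\mathcal E(\overline{\mathbf Q}_p).\tag{10}$$
This is (E3). Proposition 3 now proves Theorem A(1). ∎

### 5.4 Proof of Theorem A(2)

Let $\mathcal C$ have finite fibres over $\mathcal W$, and let $Q$ be as in (9). By Baire's theorem there is a weight at which no nonzero $c_n$ vanishes. A $p$-adic entire function with finitely many zeros is a polynomial. Hence $Q$ is a polynomial, say of degree $n$.

It suffices to show that $c_n$ has no zero. For then $\{Q=0\}$ is finite and surjective over $\mathcal W^\circ$, and so is $\mathcal C$.

Suppose that $c_n$ has a zero. After extending scalars, choose $\mathbb D\to\mathcal W^\circ$ such that the pullback of $c_n$ vanishes exactly at $0$. Over $\mathbb D^*$, the hypersurface $\{Q=0\}$ is finite flat, and $\mathcal C\times_{\mathcal W}\mathbb D^*$ is finite and surjective over it. Let $Y$ be the normalization of the union of the one-dimensional components of $\mathcal C\times_{\mathcal W}\mathbb D^*$. Then $Y\to\mathbb D^*$ is finite flat. Also $Y$ still surjects onto the hypersurface, because the latter has no isolated points.

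Put
$$T'=\mathrm{Tr}_{Y/\mathbb D^*}(T_1+\dots+T_g).$$
At a geometric point $z$, this is the trace of the direct sum of all $V(T_{i,y})$ with $y$ above $z$, counted with the multiplicities of the fibre. So $T'$ is a continuous pseudocharacter on $\mathbb D^*$.

For each $z$ we can write $Q(z,S)=\prod_{j=1}^n(1-u(y_j)S)$, with points $y_j\in Y$ above $z$. Near the puncture,
$$\sum_{i,j}v(u_i(y_j))=v(c_n(z))=a\,v(z)+b,\qquad a\ge1.$$
By (E2), the $ng$ summands are uniformly bounded below. So the largest lies between $(a\,v(z)+b)/(ng)$ and $a\,v(z)+O(1)$. By (10), $V(T'_z)$ has a slope between two fixed positive multiples of $v(z)$ whenever $v(z)$ is large. This contradicts Proposition 2. ∎

## 6. Proof of Corollary C

By uniqueness of extensions and Galois descent, we may enlarge the base field. We check (E1)–(E3) and apply Proposition 3.

**Hilbert eigenvarieties.** Let $F$ be totally real. For $\mathfrak p\mid p$, let $u_{\mathfrak p}$ be the normalized $U_{\mathfrak p}$-eigenvalue and $f_{\mathfrak p}$ the residue degree. The eigenvariety is finite over the spectral variety of $U_p$, and the $U_{\mathfrak p}$ are bounded operators [AIP2]. This gives (E1) and (E2).

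Zhu [Zhu] proves the following without any hypothesis on Sen polynomials. After a twist by a character coming from weight space, the representation of $G_{F_{\mathfrak p}}$ at each point has a nonzero period in $D^+_{\rm cris}$ on which $\varphi^{f_{\mathfrak p}}$ acts by the correspondingly twisted $U_{\mathfrak p}$-eigenvalue. This is (E3), with $K=F_{\mathfrak p}$ and $\nu_{\mathfrak p}=1/f_{\mathfrak p}$.

**Trianguline varieties.** Let $K/\mathbf Q_p$ have uniformizer $\varpi$ and residue degree $f$, and let $\bar\rho$ be an $n$-dimensional residual representation of $G_K$. The trianguline variety is the Zariski closure of the pairs $(\rho,\delta)$, where $\rho$ is a framed lift of $\bar\rho$ that is trianguline with regular parameter $\delta=(\delta_1,\dots,\delta_n)$.

Put $u_i=(\delta_1\cdots\delta_i)(\varpi)$. The space of pairs $(\rho,\delta|_{\mathcal O_K^\times})$ is closed in a finite disjoint union $W$ of open polydiscs. So (E1) holds, the map being a closed immersion.

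Let $\eta_i$ be the Galois character that agrees with $\delta_1\cdots\delta_i$ on $\mathcal O_K^\times$ and is trivial on $\varpi$. On the defining dense set, the unramified rank one $(\varphi,\Gamma_K)$-module with $\varphi^f=u_i$ maps nontrivially to $D_{\rm rig}(\bigwedge^i\rho\otimes\eta_i^{-1})$. This condition is Zariski closed by [KPX], as in Lemma 4, so it holds everywhere. Thus $v(u_i)/f$ is a slope at every point, which gives (E3). Slopes in $D^+_{\rm cris}$ are nonnegative, which gives (E2). ∎
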